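\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,citecolor=red]{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\ms}{\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\renewcommand{\H}{\mathscr{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}

\begin{document}

\title{Linear images of Cantor sets and\\ singularity of harmonic measure}
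\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $K\subset\R^n$ is Ahlfors regular of dimension $s\in[n-\frac32,n-1)$, then the harmonic measure on $TK$ is singular to the Hausdorff measure for almost every linear map $T$. In the plane, stretching $K$ by a fixed factor has this effect in all but countably many directions. The bound $n-\frac32$ is sharp, and for smaller $s$ the conclusion holds away from the points where $K$ is asymptotically flat. In contrast, for every $s\in(0,1)$ we construct an Ahlfors regular planar Cantor set whose harmonic measure keeps dimension $s$ under all linear maps of bounded distortion.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K\subset\R^n$ be a compact set which is Ahlfors regular of dimension $s$. This means that $K$ has more than one point and that $\sigma=\H^s|_K$ satisfies
\[
C_0^{-1}r^s\le\sigma(B(x,r))\le C_0r^s\quad\text{for $x\in K$ and $0<r\le\diam K$.}
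\]
When does the harmonic measure $\omega$ of $\R^n\sm K$ resemble $\sigma$? One may ask that the two measures have the same dimension or, more strongly, that they not be mutually singular.

For $s>n-1$ neither can happen, by work of Jones and Wolff \cite{JW} in the plane and of Azzam \cite{Az} in general. For $s=n-1$, Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM} showed that $\omega$ is singular to $\sigma$ on the purely unrectifiable part of $K$. For $s\le n-2$ the set is polar.

\ms

This leaves the range $n-2<s<n-1$. The dimension of $\omega$ is smaller than $s$ for many self-similar Cantor sets and their relatives \cite{Ca,MV,Ba,BZ}, and Volberg \cite{Vo} conjectured that $\omega$ is never comparable to $\sigma$ on planar sets with $s<1$. Tolsa \cite{To} proved that the dimension drops when $s\ge n-\frac32$ and $K$ lies in a $C^1$ hypersurface. It also drops when $K$ is uniformly non-flat and $s$ is close enough to $n-1$, depending on the geometric constants \cite{Az,CT}.

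David, Jeznach and Julia \cite{DJJ} disproved the conjecture by constructing Cantor sets of small dimension with $\omega\simeq\sigma$. Cai, Jeznach and Tolsa then obtained such sets in the plane for every $s\in(0,1)$ \cite[Theorem 1.1]{CJT1}, and in a line for every $s\in(0,\frac12)$ \cite[Theorem 1.1]{CJT2}. So no restriction on the dimension can save the conjecture.

These examples are adjusted to the Laplacian at every place and scale. As observed in \cite{DJJ}, the property $\omega\simeq\sigma$ is therefore not bi-Lipschitz invariant, unlike rectifiability. We show that it is not even preserved by linear maps, and that asking for this small amount of invariance restores Volberg's conjecture in an optimal range of dimensions.

\ms

Write $\omega_K$ for the equilibrium probability measure of $K$, that is, its harmonic measure with pole at infinity. For our sets the complement is connected, so any other pole gives an equivalent measure. For $T\in GL_n(\R)$ put
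\[
\omega_T(A)=\omega_{TK}(TA),\qquad A\subset K.
\]
This is the elliptic measure on $K$ of the constant coefficient operator $\operatorname{div}(T^tT)^{-1}\nabla$. For $\kappa>0$, $\kappa\ne1$, and $e\in\bS^{n-1}$, let
\[
S_ez=z+(\kappa-1)(z\cdot e)\,e
\]
be the stretching by the factor $\kappa$ in the direction $e$. We say that a property holds \emph{for generic $T$} when both of the following are true:
\begin{itemize}
\item it holds for all $T\in GL_n(\R)$ outside a set of Hausdorff dimension at most $n^2-1$;
\item for each fixed $\kappa$, it holds for $T=S_e$ for all $e$ outside a set of Hausdorff dimension at most $n-2$, which is countable if $n=2$.
\end{itemize}
Finally, set $\beta(x,r)=r^{-1}\inf_H\sup_{y\in K\cap B(x,r)}\dist(y,H)$, where $H$ runs over affine hyperplanes.

\begin{thm}\label{thm:main}
Let $n\ge2$, let $K\subset\R^n$ be a compact Ahlfors regular set of dimension $s\in(n-2,n-1)$, and let $\sigma=\H^s|_K$.
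\begin{enumerate}[(i)]
\item If $s\ge n-\frac32$, then $\omega_T$ is singular to $\sigma$ for generic $T$.
\item For any $s$ and generic $T$, $\omega_T$ is singular to the restriction of $\sigma$ to $\{x\in K:\limsup_{r\to0}\beta(x,r)>0\}$.
\end{enumerate}
\end{thm}

Part (i) has no geometric hypothesis besides Ahlfors regularity. Together with \cite{Az,AHM} it says that, for $s\ge n-\frac32$, harmonic measure can be non-singular for a positive measure set of linear images only if $s=n-1$ and $K$ has a rectifiable piece. The form of the statement is that of the projection theorems of Besicovitch and Marstrand; indeed $S_e$ becomes a projection when $\kappa=0$.

The theorem is sharp in two ways (Proposition \ref{pro:sharp}). For each $s<n-\frac32$ there is a set, contained in a hyperplane, for which no $\omega_T$ is singular to $\sigma$. And in the plane, for any $s\in(0,1)$, any countable set of directions can be exceptional. Still, for $s\ge\frac12$ only a bounded number of directions can have $\sigma\ll\omega_{S_e}$ (Corollary \ref{cor:finite}).

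\ms

Hausdorff measure plays no special role in the non-flat case. Call a compact set $K$ with more than one point \emph{thick} if there are $\alpha>n-2$ and $C$ such that, for $x\in K$ and $0<r\le\diam K$, the set $K\cap\ol B(x,r)$ carries a probability measure $\pi$ with
\begin{equation}\label{thick}
\pi(B(y,\rho r))\le C\rho^\alpha\quad\text{for all $y\in\R^n$ and $\rho>0$.}
\end{equation}
This is a form of the capacity density condition; in the plane it means that $K$ is uniformly perfect. Recall that $K$ has Assouad dimension less than $n-1$ if, for some $t<n-1$, every set $K\cap B(x,R)$ can be covered by $C(R/r)^t$ balls of any radius $r\le R$.

\begin{thm}\label{thm:general}
Let $K\subset\R^n$ be thick, with Assouad dimension less than $n-1$, and let $\sigma$ be any finite Borel measure on $K$. For generic $T$, $\omega_T$ is singular to the restriction of $\sigma$ to $\{x\in K:\liminf_{r\to0}\beta(x,r)>0\}$.
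\end{thm}

For instance, take $\sigma=\omega_K$. If such a set is uniformly non-flat, then a generic linear map moves its harmonic measure to a disjoint part of the set.

\ms

One might expect that singularity in Theorem \ref{thm:main} can be improved to dimension drop. This is false.

\begin{thm}\label{thm:dim}
Let $s\in(0,1)$ and $\Lambda>1$. There is a compact Ahlfors regular set $K\subset\R^2$ of dimension $s$ such that, whenever $\|T\|\le\Lambda$ and $\|T^{-1}\|\le\Lambda$, the measure $\omega_T$ gives no mass to sets of Hausdorff dimension less than $s$.
\end{thm}

Thus for $\frac12\le s<1$ the two questions asked at the beginning have opposite answers: equality of dimensions can persist on an open set of linear maps, and absolute continuity cannot.

\ms

Elliptic measures of different operators on the two sides of a boundary were compared by Goering and Skorobogatova \cite{GS}. Here there is a single domain, and the boundary is too small to have sides. We do not classify the flat sets that remain non-singular for all $T$ when $n\ge3$. Those that we know are locally products of a linear Cantor set with $\R^{n-2}$.

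\subsection*{Proof strategy}

We start with a blow-up, as in \cite{KPT,Az}. If $\sigma$ is not singular to $\omega_T$ for many $T$, then a single tangent measure $\mu$ of $\sigma$ is in equilibrium for many anisotropic Coulomb kernels. By analyticity it is in equilibrium for every even kernel of degree $2-n$. Geometrically, $\mu$ looks the same from all points of its support: its weighted radial projections all agree.

The homeoid measure on an ellipsoid has this property. The heart of the paper, Proposition \ref{pro:flat}, says that below dimension $n-1$ such a measure must lie in a hyperplane. To see why, move the observer by $\eps$. A cluster at distance $\tau$ appears to move by $\eps/\tau$, while the total picture does not change. At angular resolution $\eps$, the picture is therefore a stationary measure for a random walk, and a theorem of Deny forces it to be Lebesgue measure. This is incompatible with the dimension of $\mu$.

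Section \ref{sec:rigid} contains this argument, and Section \ref{sec:Green} deduces Theorems \ref{thm:main} and \ref{thm:general}. The examples are in Section \ref{sec:ex}, the only place where \cite{CJT1,CJT2} are used. For Theorem \ref{thm:dim}, the address of a point is used to guess which operator has been driving the diffusion, and the next generations of the set are adjusted to that guess.

\section{Measures in equilibrium for all linear maps}\label{sec:rigid}

Put $\Gamma(z)=\ln|z|$ if $n=2$, and $\Gamma(z)=-|z|^{2-n}$ if $n\ge3$. Let $F\subset\R^n$ be closed and let $\mu\ne0$ be a Radon measure carried by $F$. We call $(F,\mu)$ \emph{admissible} if there are $t<n-1$, $\eta>0$ and $\alpha>n-2$ such that:
\begin{enumerate}[({A}1)]
\item $\mu(B(0,R))\le CR^t$ for $R\ge1$;
\item for each $M$, $\mu(B(x,\rho))\le C_M\rho^{n-2+\eta}$ for $x\in F\cap B(0,M)$ and $\rho\le1$;
\item bounded subsets of $F$ have upper box dimension at most $t$;
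\item for $x\in F$ and $r\le1$, $F\cap\ol B(x,r)$ carries a probability measure satisfying \eqref{thick}.
\end{enumerate}
These conditions are invariant under translations. By (A2), $\mu$ vanishes on $(n-2)$-planes.

An \emph{even kernel} is a smooth even function on $\R^n\sm\{0\}$, homogeneous of degree $2-n$. If $k$ is an even kernel or $k=\Gamma\circ T$, then by (A1) and (A2) the integral
\[
\Phi_k(x_1,x_2)=\int\big[k(y-x_1)-k(y-x_2)\big]\,d\mu(y)
\]
converges absolutely. We write $\Phi(T;x_1,x_2)$ when $k=\Gamma\circ T$.

\subsection{Two preliminary lemmas}

\begin{lem}\label{lem:kernels}
The function $T\mapsto\Phi(T;x_1,x_2)$ is real analytic on $GL_n(\R)$. If, for some $\kappa\neq1$, it vanishes at $S_e$ for all $e$, then $\Phi_k(x_1,x_2)=0$ for every even kernel $k$.
\end{lem}

\begin{proof}
For complex $T$ near a real invertible matrix, $\sum_i(Tz)_i^2$ has real part at least $c|z|^2$. So the integrand extends holomorphically in $T$, with an integrable majorant. This gives analyticity.

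For $|\theta|=1$ we have $\Gamma(S_e\theta)=h((\theta\cdot e)^2)$, where, with $b=\kappa^2-1$,
\[
h(u)=\tfrac12\ln(1+bu)\ \text{ if $n=2$},\qquad h(u)=-(1+bu)^{(2-n)/2}\ \text{ if $n\ge3$}.
\]
Let $Y$ be a spherical harmonic of degree $2j$, with $j\ge1$ if $n=2$. The Funk--Hecke formula gives
\[
\int_{\bS^{n-1}}\Gamma(S_ez)Y(e)\,de=c_j|z|^{2-n}Y(z/|z|).
\]
Here $c_j$ is a nonzero multiple of the inner product of $h$ with the $j$-th orthogonal polynomial for the weight $u^{-1/2}(1-u)^{(n-3)/2}$ on $(0,1)$.

Suppose that $c_j=0$. Subtract from $h$ its projection on the polynomials of degree less than $j$. The remainder is orthogonal to all polynomials of degree at most $j$, so it has $j+1$ zeros in $(0,1)$. By Rolle's theorem $h^{(j)}$ vanishes somewhere, which is false.

Hence $\Phi_k(x_1,x_2)=0$ for $k(z)=|z|^{2-n}Y(z/|z|)$. This is also true in the omitted case, where $k$ is constant. Sums of such kernels are dense for the $C^1$ norm on the sphere, and $\Phi_k(x_1,x_2)$ is continuous for that norm.
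\end{proof}

We use the following theorem of Deny \cite{De}. \emph{Let $q$ be a probability measure on $\R^d$ whose support generates a dense subgroup. Every continuous $f\ge0$ with $f(z)=\int f(z+w)\,dq(w)$ for all $z$ is an integral of exponentials $z\mapsto\exp(c\cdot z)$ against a positive measure in $c$.} In particular, $f$ is constant if it has polynomial growth. We need a version with infinitely many small jumps; see \cite{BS} for related results.

\begin{lem}\label{lem:liouville}
Let $J$ be a measure on $\R^d\sm\{0\}$ with $\int\min(1,|w|)\,dJ<\infty$, whose support generates a dense subgroup. Let $f\ge0$ be smooth, with $f$ and $\nabla f$ of polynomial growth. If $\int[f(z+w)-f(z)]\,dJ(w)=0$ for all $z$, then $f$ is constant.
\end{lem}

\begin{proof}
Write $J=J_0+J_1$ with $J_1=\min(1,|w|)J$, and let $c>0$ be the mass of $J_1$. Let $(X_u)_{u\ge0}$ be the pure jump process with L\'evy measure $J_0$, and let $L_0$ be its generator. Its jumps are bounded, so its moments grow polynomially in $u$.

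The equation reads $(c-L_0)f=g$, where $g(z)=\int f(z+w)\,dJ_1(w)$. Dynkin's formula gives
\[
f(z)=\int_0^\infty e^{-cu}\,\mathbb E\,g(z+X_u)\,du=\int f(z+w)\,dq(w),
\]
where $q$ is the convolution of $J_1$ with $\int_0^\infty e^{-cu}\,\mathrm{Law}(X_u)\,du$. This is a probability measure. Its support contains that of $J$, because $X_u\to0$ as $u\to0$. Deny's theorem applies.
\end{proof}

\subsection{Flatness}

\begin{pro}\label{pro:flat}
Let $(F,\mu)$ be admissible. If $\Phi_k=0$ on $F\times F$ for every even kernel $k$, then $F$ is contained in a hyperplane.
\end{pro}

\begin{proof}
We shall prove the following claim: \emph{for each $x_0\in F$, $\mu$ is carried by finitely many hyperplanes through $x_0$.}

This is enough. The claim provides a hyperplane $H$ with $\mu(H)>0$. If there were a point $x_0\in F\sm H$, then $\mu|_H$ would be carried by finitely many $(n-2)$-planes, which is impossible.

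Suppose that the claim fails, with $x_0=0$. Put $d=n-1$, fix $t_1\in(t,d)$, and set $c_0=1-t/t_1$. Choose an integer $N>2d/c_0$. We can select, one after the other, $N$ points of $\supp\mu$ of which any $n$ are linearly independent. Choose coordinates $y=(y',y_n)\in\R^d\times\R$ in which none of them has $y_n=0$. Surround them by small closed balls $P_1,\dots,P_N$, disjoint from $\{y_n=0\}$, so that any $n$ points taken from distinct balls are still independent.

The direction of $y$ is recorded by $p(y)=y'/y_n$. Let $\nu_i$ be the image of $\mu|_{P_i}$ under $p$, normalized to have mass $1$.

\ms\noindent\emph{Step 1: choice of the scales and of a ball.}
Set
\[
D_{i,k}=\big\{u\in\R^d:\ \nu_i(B(u,2^{1-k}))\le2^{t_1}\nu_i(B(u,2^{-k}))\big\}.
\]
By (A3), $\supp\nu_i$ has upper box dimension at most $t$. Hence $\nu_i(B(u,2^{-k}))\ge2^{-k(t+o(1))}$ for $\nu_i$-almost every $u$. For such $u$, the set of $k$ with $u\in D_{i,k}$ has lower density at least $c_0$.

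By Fatou's lemma, the set of $k$ with $\nu_i(D_{i,k})\ge c_0/2$ has lower density at least $c_0/2$. Since $Nc_0/2>n-1$, there are $n$ indices $i$ and a sequence $k_j\to\infty$ such that
\begin{equation}\label{thin}
\nu_i(D_{i,k_j})\ge c_0/2\quad\text{for all $j$ and for these $n$ indices.}
\end{equation}

Put $\eps_j=2^{-k_j}$. By (A4) there are probability measures $\pi_j$ on $\ol B(0,1)\cap\eps_j^{-1}F$ with $\pi_j(B(y,\rho))\le C\rho^\alpha$. Passing to a subsequence, $\pi_j\to\pi$ weakly. The probability measure $\pi$ vanishes on $(n-2)$-planes, because $\alpha>n-2$.

Call $\xi\in\R^n\sm\{0\}$ \emph{special} if $\{\xi\cdot a:a\in\supp\pi\}$ is countable. All special vectors are parallel, since otherwise $\supp\pi$ would lie in countably many $(n-2)$-planes. No hyperplane through $0$ meets $n$ of our balls. So one of the indices in \eqref{thin}, which we now fix and call $i$, satisfies
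\begin{equation}\label{transv}
\xi\cdot y\ne0\quad\text{for all $y\in P_i$ and all special $\xi$.}
\end{equation}

\noindent\emph{Step 2: choice of a direction.}
Take $U$ with $p(P_i)\subset B(0,U-1)$, and let $\cC=\{z:|z'|<U|z_n|\}$. Fix $\gamma\in(0,1)$ with $\gamma>t-n+2$, and set $\psi(\tau)=\min(1,|\tau|^{-\gamma})$. Let $\lambda$ be the image of $\psi(y_n)|y_n|^{2-n}\mu|_\cC$ under the map
\[
y\mapsto(u,\tau)=(p(y),y_n).
\]
By (A1) and (A2), $\lambda$ is finite. Disintegrate it as $d\lambda(u,\tau)=dW_u(\tau)\,d\nu(u)$, where each $W_u$ is a probability measure on $\R\sm\{0\}$. Note that $\nu_i\le C\nu$.

We also need to control the mass close to the observers. For $x\in F\cap\ol B(0,1)$ and $l\ge1$, let $\vartheta_{x,l}$ be the image under $y\mapsto p(y-x)$ of
\[
|y_n-x_n|^{2-n}\mu\big|_{(x+\cC)\cap B(x,2^{-l})}.
\]
Its mass is at most $C2^{-l\eta}$ by (A2). Hence the measures
\[
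\vartheta_j=\nu+\sum_{l\ge1}2^{l\eta/2}\Big(\vartheta_{0,l}+\int\vartheta_{\eps_ja,l}\,d\pi_j(a)\Big)
\]
have bounded mass. For $u\in\supp\nu$ set
\[
X_j(u)=\frac1{\nu(B(u,\eps_j))}\int\Big(1+\frac{|v-u|}{\eps_j}\Big)^{-d-1}d\vartheta_j(v).
\]
On a cube of diameter less than $\eps_j$, the integral of $\nu(B(u,\eps_j))^{-1}$ against $\nu$ is at most $1$. Summing over a grid of such cubes gives $\int X_j\,d\nu\le C$. So there is $L$ such that $\nu_i(\{X_j>L\})\le c_0/4$ for all $j$.

By \eqref{thin}, the points that belong to $D_{i,k_j}\cap\{X_j\le L\}$ for infinitely many $j$ form a set of positive $\nu_i$-measure. We choose $u_0\in p(P_i)$ in this set so that, with respect to $\nu$:
\begin{itemize}
\item $u_0$ is a Lebesgue point of $d\nu_i/d\nu$, with a positive value;
\item $u_0$ is a Lebesgue point of $u\mapsto\int h\,dW_u$ for all $h\in C_c(\R\sm\{0\})$.
\end{itemize}
For the second condition it is enough to consider a countable dense family of functions $h$. After passing to a subsequence,
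\begin{equation}\label{u0}
u_0\in D_{i,k_j}\quad\text{and}\quad X_j(u_0)\le L\quad\text{for all $j$.}
\end{equation}

Let $m_j$ and $\lambda_j$ be obtained from $\nu$ and $\lambda$ by the change of variable $v=(u-u_0)/\eps_j$ and division by $\nu(B(u_0,\eps_j))$. Then $m_j(B(0,1))=1$ and $\int(1+|v|)^{-d-1}dm_j\le L$. Along a further subsequence, $m_j$ converges vaguely to a measure $m\ne0$ satisfying the same integral bound. By the Lebesgue point property,
\begin{equation}\label{product}
\lambda_j\to m\otimes W\quad\text{vaguely on $\R^d\times(\R\sm\{0\})$, where $W=W_{u_0}$.}
\end{equation}

\noindent\emph{Step 3: the equation for $m$.}
Let $g\in C_c^\infty(\R^d)$ be nonnegative. The function
\[
\mathsf k_j(z)=\frac{|z_n|^{2-n}}{\nu(B(u_0,\eps_j))}\;g\Big(\frac{p(z)-u_0}{\eps_j}\Big),
\]
extended by $0$ on $\{z_n=0\}$, is an even kernel. It vanishes outside $\cC$ for large $j$. Our hypothesis gives
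\begin{equation}\label{identity}
\iint\big[\mathsf k_j(y-\eps_ja)-\mathsf k_j(y)\big]\,d\mu(y)\,d\pi_j(a)=0.
\end{equation}
Let $\chi$ be continuous and even, nondecreasing on $[0,\infty)$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Fix a small $\rho>0$ and split \eqref{identity} with the weights $1-\chi(y_n/\rho)$ and $\chi(y_n/\rho)$. We take $j$ so large that $\eps_j\le\rho/4$.

In the first part $|y_n|\le\rho$. If $|x|\le\eps_j$ and $\mathsf k_j(y-x)\ne0$, then $y\in x+\cC$ and $|y-x|\le2(U+1)\rho$. Choose $l$ with $2(U+1)\rho<2^{-l}\le4(U+1)\rho$. The first part is then bounded by
\[
C_g2^{-l\eta/2}X_j(u_0)\le C_g\,\rho^{\eta/2},
\]
where the last constant does not depend on $\rho$ or $j$.

In the second part write $\tau=y_n$ and $u=p(y)=u_0+\eps_jv$. We have the exact formula
\[
p(y-\eps_ja)=u+\eps_j\,\frac{a_nu-a'}{\tau-\eps_ja_n}.
\]
If $\mathsf k_j(y-\eps_ja)\ne0$, the same formula with the roles of the two observers exchanged gives $|v|\le C_g/\rho$. In particular $y\in\cC$ for large $j$. So the second part is the integral against $d\lambda_j(v,\tau)\,d\pi_j(a)$ of
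\[
\frac{\chi(\tau/\rho)}{\psi(\tau)}\bigg[\,\Big|1-\frac{\eps_ja_n}{\tau}\Big|^{2-n}g\Big(v+\frac{a_nu-a'}{\tau-\eps_ja_n}\Big)-g(v)\bigg].
\]
These functions are supported in $\{|v|\le C_g/\rho,\ |\tau|\ge\rho/2\}$ and converge uniformly as $j\to\infty$. They are bounded by $C|\tau|^{\gamma-1}$ for $|\tau|\ge1$, so large values of $|\tau|$ contribute uniformly little. Put $b(a)=a_nu_0-a'$. By \eqref{product} and \eqref{identity},
\[
\bigg|\iiint\frac{\chi(\tau/\rho)}{\psi(\tau)}\Big[g\Big(v+\frac{b(a)}\tau\Big)-g(v)\Big]\,dm(v)\,dW(\tau)\,d\pi(a)\bigg|\le C_g\,\rho^{\eta/2}.
\]

Now let $\rho\to0$. On $\{|\tau|\le1\}$ the term $g(v)$ is integrable, and monotone convergence applies to the other term. Let $J$ be the image of $\pi\otimes\psi^{-1}W$ under $(a,\tau)\mapsto b(a)/\tau$, with any mass at the origin removed. Then $\int\min(1,|w|)\,dJ<\infty$ because $\gamma<1$, and we have proved that
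\begin{equation}\label{stationary}
\iint\big[g(v+w)-g(v)\big]\,dm(v)\,dJ(w)=0.
\end{equation}

\noindent\emph{Step 4: conclusion.}
Fix $\tau_*\ne0$ in $\supp W$. The closed subgroup of $\R^d$ generated by $\supp J$ contains $b(a)/\tau_*$ for all $a\in\supp\pi$. If it were a proper subgroup, there would be $\zeta\ne0$ with $\zeta\cdot b(a)\in\tau_*\bZ$ for all these $a$. The vector $\xi=(\zeta,-\zeta\cdot u_0)$ would then be special. But $\xi$ is orthogonal to $(u_0,1)$, and $u_0\in p(P_i)$. This contradicts \eqref{transv}.

Apply \eqref{stationary} to the translates of $g$. The function $f(z)=\int g(v+z)\,dm(v)$ satisfies the hypotheses of Lemma \ref{lem:liouville}, so it is constant. As $g$ is arbitrary, $m$ is a positive multiple of Lebesgue measure. Since $u_0$ is a Lebesgue point of $d\nu_i/d\nu$ with a positive value,
\[
\frac{\nu_i(B(u_0,2\eps_j))}{\nu_i(B(u_0,\eps_j))}\longrightarrow\frac{m(B(0,2))}{m(B(0,1))}=2^d>2^{t_1}.
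\]
This contradicts \eqref{u0}, and proves the claim.
\end{proof}

\section{Green's function and singularity of harmonic measure}\label{sec:Green}

\subsection{Blow-up}

Let $K$ be thick. Its Green function with pole at infinity is $G_K=\Gamma*\omega_K-c_K$, where the constant $c_K$ is such that $G_K=0$ on $K$. It is continuous, nonnegative and subharmonic on $\R^n$. We use the classical boundary H\"older estimate under the capacity density condition (see \cite{An}): there are $\eta>0$ and $C$, depending only on $n$ and the constants in \eqref{thick}, such that
\begin{equation}\label{holder}
\sup_{B(x,\rho r)}G_K\le C\rho^\eta\sup_{B(x,r)}G_K\quad\text{for $x\in K$, $r\le\diam K$, $\rho\le1$.}
\end{equation}
It has the following standard consequence.

\begin{lem}\label{lem:decay}
For $x$, $r$ and $\rho$ as in \eqref{holder}, $\omega_K(B(x,\rho r))\le C\rho^{n-2+\eta}\,\omega_K(B(x,r))$.
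\end{lem}

\begin{proof}
Let $M(r)$ be the mean of $G_K$ on $\partial B(x,r)$. Jensen's formula and subharmonicity give
\begin{equation}\label{jensen}
M(r)=c_n\int_0^r\omega_K(B(x,u))\,\frac{du}{u^{n-1}},\qquad M(r)\le\sup_{B(x,r)}G_K\le CM(2r).
\end{equation}
By \eqref{holder}, $M(\rho r)\le C\rho^\eta M(r)$. For a fixed small $\rho_0$ this yields
\[
M(r)\le2\big(M(r)-M(\rho_0r)\big)\le Cr^{2-n}\omega_K(B(x,r)).
\]
It remains to use $(\rho r)^{2-n}\omega_K(B(x,\rho r))\le CM(2\rho r)$ for $\rho\le\frac12$.
\end{proof}

Now let $K$ and $\sigma$ be as in Theorem \ref{thm:general}, and fix $t$ strictly between the Assouad dimension of $K$ and $n-1$. Let $E_T$ be the set of $x\in\supp\sigma$ such that, for some $c\in(0,\infty)$,
\begin{equation}\label{lebesgue}
|\omega_T-c\sigma|(\ol B(x,r))=o\big(\sigma(\ol B(x,r))\big)\quad\text{as $r\to0$.}
\end{equation}
By the differentiation theorem for measures \cite{Ma}, for a Borel set $K'\subset K$ the measures $\omega_T$ and $\sigma|_{K'}$ are mutually singular if and only if $\sigma(E_T\cap K')=0$. Set $Z(x)=\{T:x\in E_T\}$.

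Fix $x\in\supp\sigma$. We call a sequence $r_j\to0$ \emph{good} if
\[
\sigma(\ol B(x,Rr_j))\le CR^t\,\sigma(\ol B(x,r_j))\quad\text{for all $j$ and all $R\ge1$.}
\]
In the setting of Theorem \ref{thm:main}, every sequence is good. In general $\H^t(K)=0$, so $r^{-t}\sigma(\ol B(x,r))$ is unbounded as $r\to0$ for $\sigma$-almost every $x$. At such a point we get a good sequence by nearly maximizing this ratio over $r\ge1/j$.

Given a good sequence, set $K_j=(K-x)/r_j$ and $\mu_j(A)=\sigma(x+r_jA)/\sigma(\ol B(x,r_j))$. Along a subsequence, $K_j$ converges locally in Hausdorff distance to a closed set $F\ni0$, and $\mu_j$ converges vaguely to a measure $\mu\ne0$ carried by $F$. It is important that $(F,\mu)$ is chosen independently of $T$.

\begin{lem}\label{lem:blowup}
If $T\in Z(x)$, then $(F,\mu)$ is admissible, and the function
\[
G^T(z)=\int\big[\Gamma(z-Ty)-\Gamma(Ty)\big]\,d\mu(y)
\]
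is nonnegative and vanishes on $TF$. In particular $\Phi(T;\cdot,\cdot)=0$ on $F\times F$.
\end{lem}

\begin{proof}
Properties (A1), (A3) and (A4) pass directly to the limit. With $c$ as in \eqref{lebesgue}, put
\[
\omega_j(A)=\frac{\omega_T(x+r_jA)}{c\,\sigma(\ol B(x,r_j))}.
\]
By \eqref{lebesgue}, $\omega_j\to\mu$ vaguely. Also $\omega_T(\ol B(x,r))\le C\sigma(\ol B(x,r))$ for all $r$, so
\[
\omega_j(B(0,R))\le CR^t\quad\text{for $R\ge1$.}
\]
Lemma \ref{lem:decay}, applied to the thick set $TK$, now gives
\[
\omega_j(B(y,\rho))\le C_M\rho^{n-2+\eta}\quad\text{for $y\in K_j\cap B(0,M)$ and $\rho\le1$.}
\]
This proves (A2).

The function $G_j(z)=\int[\Gamma(z-Ty)-\Gamma(Ty)]\,d\omega_j(y)$ is a positive multiple of $G_{TK}(Tx+r_jz)$. So it is nonnegative and vanishes on $TK_j$. For bounded $z$, the first of the two bounds on $\omega_j$ shows that the region $|y|>R$ contributes $O(R^{t+1-n})$. The second shows that small neighborhoods of the two singularities contribute uniformly little. Hence $G_j(z_j)\to G^T(z)$ whenever $z_j\to z$, and the lemma follows.
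\end{proof}

\subsection{The flat case}

The next lemma is a version for unbounded sets of the obstruction found by Tolsa \cite{To}. We give a short proof of what we need.

\begin{lem}\label{lem:half}
Let $n-2<s<n-1$, and let $\mu$ be a measure whose support $F$ contains $0$ and lies in a hyperplane $H$. Assume that $\mu(B(x,r))\simeq r^s$ for all $x\in F$ and $r>0$. If $G(z)=\int[\Gamma(z-y)-\Gamma(y)]\,d\mu(y)$ is nonnegative and vanishes on $F$, then $s<n-\frac32$.
\end{lem}

\begin{proof}
Put $\delta=s-n+2\in(0,1)$. Splitting the integral into dyadic annuli shows that $G$ is H\"older continuous with exponent $\delta$. Thus $G(z)\le C\dist(z,F)^\delta$.

Choose an open $(n-1)$-ball $D\subset H\sm F$ whose boundary meets $F$, with center $a$ and radius $\rho$. Any point of $F$ can serve as the origin in the formula for $G$. So we may assume that $0\in F\cap\partial D$ and that $H=\{z_n=0\}$.

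For $z=(0,R)$ the integrand defining $G(z)$ is nonnegative on $H$, and it is at least $cR^{2-n}$ for $|y|\le R$. Hence $G(0,R)\ge cR^\delta$. Since $s<n-1$, the set $F$ is porous in $H$. So for each $R\le\rho$ there is an $(n-1)$-ball
\[
D_R\subset(H\sm D)\cap\{R/2<|y|<R\}
\]
of radius $cR$, at distance at least $cR$ from $F$. By Harnack's inequality, $G\ge cR^\delta$ on $D_R$.

The harmonic measure of $\R^n\sm(H\sm D)$ with pole $z\in D$ is given by the formula of M.~Riesz (see \cite{La}): its density on $H\sm D$ is
\[
c_n\Big(\frac{\rho^2-|z-a|^2}{|y-a|^2-\rho^2}\Big)^{1/2}|z-y|^{1-n}.
\]
Take $z=ra/\rho$ with $r$ small. For $r\le R\le\rho$, this density is at least $c(r/R)^{1/2}R^{1-n}$ on $D_R$. As $G$ is continuous, nonnegative, and harmonic off $H\sm D$,
\[
Cr^\delta\ge G(z)\ge c\sum_R(r/R)^{1/2}R^\delta=cr^\delta\sum_R(R/r)^{\delta-1/2},
\]
where $R$ runs over the powers of $2$ in $[r,\rho]$. Letting $r\to0$ shows that $\delta<\frac12$.
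\end{proof}

\subsection{The exceptional set}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
Let $K'$ be the set on which singularity is claimed, so that $K'=K$ in Theorem \ref{thm:main}(i). Let $\cP$ be either the sphere $\bS^{n-1}$, which parametrizes the maps $S_e$ for a fixed $\kappa$, or the group of matrices with positive determinant. In both cases $\cP$ is a connected real analytic manifold; call its dimension $D$. Negative determinants need no separate treatment, since $\omega_T$ does not change when $T$ is followed by a reflection.

We first show that for $\sigma$-almost every $x\in K'$,
\begin{equation}\label{zero}
\text{$Z(x)\cap\cP$ lies in the zero set of a nonzero analytic function on $\cP$.}
\end{equation}
We may assume that $Z(x)$ contains some $T_0$.

In Theorem \ref{thm:general} take any good sequence, and in Theorem \ref{thm:main}(ii) take a sequence along which $\beta(x,r_j)$ is bounded below. In both cases $F$ is not contained in a hyperplane. In Theorem \ref{thm:main}(i) take any sequence. Then $\mu$ is Ahlfors regular at all scales, with support $F$. By Lemma \ref{lem:blowup} we can apply Lemma \ref{lem:half} to its image under $T_0$, and again $F$ is not contained in a hyperplane.

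By Proposition \ref{pro:flat} and Lemma \ref{lem:kernels}, there are $x_1,x_2\in F$ such that the analytic function $\Phi(\cdot\,;x_1,x_2)$ is not identically zero on $\cP$. It vanishes on $Z(x)\cap\cP$ by Lemma \ref{lem:blowup}. This proves \eqref{zero}.

\ms

The exceptional set is a countable union of sets
\[
\cE_c=\{T\in\cP:\sigma(E_T\cap K')\ge c\},\qquad c>0.
\]
Suppose that the closure $\ol{\cE_c}$ has dimension greater than $D-1$, or that $D=1$ and $\ol{\cE_c}$ is uncountable. Zero sets of nonzero analytic functions have dimension at most $D-1$, and they are finite on the circle. So $\ol{\cE_c}$ carries a probability measure $\mathfrak m$ that vanishes on all of them: take a Frostman measure in the first case and a nonatomic measure in the second.

Choose $T_1,T_2,\ldots\in\cE_c$ whose empirical measures converge weakly to $\mathfrak m$. For example, take an independent sample from $\mathfrak m$ and move its $j$-th term by less than $1/j$. By \eqref{zero}, for $\sigma$-almost every $x\in K'$ the set $Z(x)\cap\cP$ lies in a closed $\mathfrak m$-null set. Hence the set of $j$ with $x\in E_{T_j}$ has density zero. By dominated convergence,
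\[
c\le\frac1N\sum_{j=1}^N\sigma(E_{T_j}\cap K')\longrightarrow0,
\]
a contradiction.
\end{proof}

\begin{cor}\label{cor:finite}
In Theorem \ref{thm:main}, let $n=2$ and $s\ge\frac12$. There is $N$, depending only on $s$, $C_0$ and $\kappa$, such that $\sum_e\sigma(E_{S_e})\le N\sigma(K)$. In particular, $\sigma\ll\omega_{S_e}$ for at most $N$ vectors $e$.
\end{cor}

\begin{proof}
Consider the measures $\mu$ that are Ahlfors regular of dimension $s$ at all scales, with constant $C_0^2$, have $0\in\supp\mu$, and are such that for some $e$ the function $G^{S_e}$ is nonnegative and vanishes on $S_e\supp\mu$. This class is compact, by the convergence argument in Lemma \ref{lem:blowup}. It contains the blow-ups at the points of $\bigcup_eE_{S_e}$.

As above, each $\mu$ in the class has points $x_1,x_2\in\supp\mu$ for which $e\mapsto\Phi(S_e;x_1,x_2)$ is not identically zero. Suppose that $\mu_j\to\mu$, and approximate $x_1,x_2$ by points of $\supp\mu_j$. The corresponding functions of the angle of $e$ converge uniformly in a complex strip, so by Hurwitz's theorem their number of zeros on the circle is bounded for large $j$. By compactness there is $N$ such that each $x$ belongs to at most $N$ of the sets $E_{S_e}$. Integrate against $\sigma$.
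\end{proof}

\section{Cantor set constructions}\label{sec:ex}

We use two standard comparisons, of a kind that goes back to \cite{Ca,MV}. First, let $u,v\ge0$ be continuous in an open set, harmonic off $K$ and zero on $K$. Then
\begin{equation}\label{comp1}
u\le Cv\quad\Longrightarrow\quad\Delta u\le C\Delta v,
\end{equation}
because $Cv-u$ is nonnegative and harmonic where it is positive, hence subharmonic.

Second, let $K\subset\R^2$ be thick with connected complement, and suppose that $K'=K\cap B(z,r)$ is nonempty and contained in $B(z,r/2)$. Then, with absolute constants,
\begin{equation}\label{comp2}
\omega_K|_{K'}\simeq\omega_K(K')\,\omega_{K'}.
\end{equation}
Indeed, by Harnack's inequality $G_K/G_{K'}$ is comparable to a constant on $\partial B(z,3r/4)$. The maximum principle extends this to the disk, and \eqref{comp1} applies.

\subsection{Sharpness of Theorem \ref{thm:main}}

\begin{pro}\label{pro:sharp}
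\begin{enumerate}[(i)]
\item For $n-2<s<n-\frac32$ there is a compact Ahlfors regular set $K\subset\R^n$ of dimension $s$ such that no $\omega_T$ is singular to $\H^s|_K$.
\item For $s\in(0,1)$, $\kappa\ne1$ and any sequence $(e_j)$ in $\bS^1$, there is a compact Ahlfors regular set $K\subset\R^2$ of dimension $s$ such that no $\omega_{S_{e_j}}$ is singular to $\H^s|_K$.
\end{enumerate}
\end{pro}

\begin{proof}
(i) Let $K_0\subset\R\times\{0\}\subset\R^2$ be the set from \cite{CJT2} with dimension $s-n+2$. If $n=2$, take $K=K_0$: all its linear images are similar to it.

If $n\ge3$, take $K=K_0\times[0,1]^{n-2}$. Up to a similarity, $T$ maps the cylinder $K_0\times\R^{n-2}$ to itself. The function $v(z)=G_{K_0}(z_1,z_2)$ vanishes on the cylinder, is positive and harmonic elsewhere, and $\Delta v$ is comparable to $\H^s$ on the cylinder. Near the image of a point of $K_0\times(0,1)^{n-2}$, the set $TK$ coincides with the cylinder. The complement of $TK$ is a uniform domain \cite[Section 2]{DFM}. So the boundary Harnack principle \cite[Theorem 1]{Ai} gives $G_{TK}\simeq v$ near such a point, and \eqref{comp1} gives $\omega_{TK}\simeq\H^s$ there.

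(ii) Let $E\subset B(0,1)$ be the set from \cite{CJT1} with dimension $s$. For $c$ small enough in terms of $\kappa$, the set
\[
K=\{0\}\cup\bigcup_{j\ge1}4^{-j}\big((1,0)+cS_{e_j}^{-1}E\big)
\]
is Ahlfors regular. The map $S_{e_j}$ sends its $j$-th piece to a copy of $E$, and \eqref{comp2} applies to that copy.
\end{proof}

\subsection{A set with no dimension drop for any operator of bounded distortion}

We now prove Theorem \ref{thm:dim}. Let $\cT$ be the compact set of maps $T$ in the statement, and put $a=1/(10\Lambda^3)$. Constants may depend on $s$ and $\Lambda$.

The set from \cite{CJT1} satisfies $G(z)\le C\dist(z,\cdot)^s$ on bounded sets, by \eqref{jensen}. Let $E\subset B(0,a)$ be a union of $M^2$ disjoint copies of it, of diameter $\simeq a/M$, placed on a square grid with gaps $\simeq a/M$. Enlarging a set decreases its Green function, so
\begin{equation}\label{GE}
G_E(z)\le C\dist(z,E)^s\quad\text{for $z\in B(0,2)$.}
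\end{equation}
Let $X_\rho$ be a maximal $\rho$-separated subset of $E$, with cardinality $N_\rho$, and set $\lambda_\rho=N_\rho^{-1/s}$. For small $\rho$ we have $N_\rho\ge cM^{2-s}\rho^{-s}$. We can therefore fix $M$ so that
\[
\lambda_\rho\simeq\rho\quad\text{and}\quad\lambda_\rho\le\rho/(4\Lambda)\quad\text{for all small $\rho$.}
\]

For $A\in\cT$ and small $\rho$, the \emph{rule} $(\rho,A)$ replaces a disk $Q=B(z_Q,r_Q)$ by its children
\[
Q_x=B(z_Q+r_QA^{-1}x,\lambda_\rho r_Q),\qquad x\in X_\rho.
\]
They are disjoint and lie in $B(z_Q,2\Lambda ar_Q)$. Start from the unit disk and apply some rule to each disk that appears. We get a Cantor set $K$.

Since $N_\rho\lambda_\rho^s=1$, the measure that splits mass equally between children gives mass $r_Q^s$ to $Q$. A disk of radius $r\in[\lambda_\rho r_Q,r_Q]$ centered on $K\cap Q$ meets $\simeq(r/\rho r_Q)^s$ children of $Q$. So $K$ is Ahlfors regular of dimension $s$ and $\diam K\simeq1$, with constants that do not depend on the rules chosen. For $T\in\cT$,
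\begin{equation}\label{sep}
T(K\cap Q)\subset\ol B\Big(Tz_Q,\frac{r_Q}{5\Lambda}\Big),\qquad T(K\sm Q)\cap B\Big(Tz_Q,\frac{r_Q}\Lambda\Big)=\emptyset.
\end{equation}

\begin{lem}\label{lem:stable}
Let $K_1,K_2\subset B(0,1)$ be Ahlfors regular of dimension $s$, with diameter $\simeq1$, at Hausdorff distance at most $\eps$. Then $|G_{K_1}-G_{K_2}|\le C\eps^\eta$. If $K_2=E$, then $G_{K_1}\le G_E+C\eps^s$.
\end{lem}

\begin{proof}
Let $m=\sup_{K_2}G_{K_1}$. By the maximum principle, $G_{K_1}\le G_{K_2}+m$. The Green functions are uniformly bounded on $B(0,2)$, so $m\le C\eps^\eta$ by \eqref{holder}. The first estimate follows by symmetry.

If $K_2=E$, apply \eqref{holder} in disks of radius $R\eps$ centered on $K_1$. With \eqref{GE} this gives $m\le CR^{-\eta}((R\eps)^s+m)$, provided that $R\eps\le\diam K_1$. A large constant $R$ yields $m\le C\eps^s$. For larger $\eps$ the bound is trivial.
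\end{proof}

Let $K_{\rho,A}$ be the self-similar set obtained by always using the rule $(\rho,A)$. Denote by $p_T(\rho,A,x)$ the mass that its measure $\omega_T$ gives to the child $x$ of the unit disk, and set
\[
P_T(\rho,A)=\max_xp_T(\rho,A,x).
\]
For a general $K$, set $q_T(Q,x)=\omega_T(Q_x)/\omega_T(Q)$.

\begin{lem}\label{lem:rules}
For each small $\rho$ there are a finite set $\cN_\rho\subset\cT$ and an integer $L_\rho$ such that the following holds for all $T\in\cT$, with $C$ independent of $\rho$.
\begin{enumerate}[(i)]
\item Some $A\in\cN_\rho$ satisfies $P_T(\rho,A)\le C/N_\rho$.
\item If the rule $(\rho,A)$ is used for $Q$ and for $L_\rho$ generations of its descendants, then
\[
q_T(Q,x)+N_\rho^{-1}\simeq p_T(\rho,A,x)+N_\rho^{-1}\quad\text{for all $x\in X_\rho$.}
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{sep}, the $\omega_T$-mass of the child $x$ of the unit disk is $\frac1{2\pi}\int G_{TK}\,\Delta\varphi$. Here $\varphi$ is a cut-off function at scale $\lambda_\rho/\Lambda$ around $TA^{-1}x$, with $\|\Delta\varphi\|_1\le C$.

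The set $AK_{\rho,A}$ is at Hausdorff distance at most $C\rho$ from $E$. By Lemma \ref{lem:stable} and \eqref{GE}, its Green function is at most $C\rho^s$ on $\supp\varphi$. Thus $P_A(\rho,A)\le C/N_\rho$. The first estimate of Lemma \ref{lem:stable} shows that $P_T(\rho,A)$ is continuous in $T$. So the bound persists, with $2C$, for $T$ near $A$, and (i) follows from the compactness of $\cT$.

For (ii), rescale $Q$ to the unit disk. Then $K\cap Q$ becomes a set at Hausdorff distance at most $C\lambda_\rho^{L_\rho}$ from $K_{\rho,A}$. By Lemma \ref{lem:stable}, if $L_\rho$ is large, the measures $\omega_T$ of these two sets give the child $x$ masses that differ by at most $1/N_\rho$. We conclude with \eqref{sep} and \eqref{comp2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Fix small numbers $\rho_i\to0$, and write $N_i$, $\cN_i$ and $L_i$ for the corresponding objects. We build $K$ in stages, following the ``explore, then commit'' scheme of sequential statistics. Stage $i$ depends on two integers $m_i$ and $m_i'$, and has two phases.

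\ms\noindent\emph{Testing.} For each $A\in\cN_i$ in turn, apply the rule $(\rho_i,A)$ to all disks for $m_i+L_i$ generations. Let $Q$ be a disk obtained at the end of all these tests. For each $A$, its address records $m_i$ digits of $X_{\rho_i}$ from the first $m_i$ generations of the test of $A$. The \emph{score} of $A$ is the highest frequency of a digit among them. Let $A(Q)\in\cN_i$ have the lowest score.

\ms\noindent\emph{Commitment.} Apply the rule $(\rho_i,A(Q))$ to $Q$ and its descendants for $m_i'+L_i$ generations. We call the first $m_i'$ of these generations \emph{tuned}.

\ms

Fix $T\in\cT$, and draw a point $z$ according to $\omega_T$. In the test of $A$, the frequency of a digit $x$ differs from the average of its conditional probabilities $q_T(\cdot,x)$ by an average of $m_i$ martingale differences, each bounded by $1$. By Azuma's inequality, this difference exceeds $1/N_i$ with probability at most $2\exp(-m_i/2N_i^2)$. Choose $m_i$ so that
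\[
2N_i\,\#\cN_i\,\exp(-m_i/2N_i^2)\le2^{-i}.
\]
This choice does not depend on $T$. By the Borel--Cantelli lemma and Lemma \ref{lem:rules}(ii), almost surely, for all large $i$ and all $A\in\cN_i$,
\[
\operatorname{score}(A)+N_i^{-1}\simeq P_T(\rho_i,A)+N_i^{-1}.
\]
By Lemma \ref{lem:rules}(i), the selected map then satisfies $P_T(\rho_i,A(Q))\le C/N_i$. Using (ii) again, we see that in every tuned generation of stage $i$ the conditional probability of the digit of $z$ is at most $C/N_i$.

Give the weight $\ln N_i\ge1$ to each generation of stage $i$. Choose $m_i'$ so that the total weight of the generations that are not tuned, in stages $1$ to $i+1$, is at most $m_i'/i$. This is possible because that weight does not depend on any $m_l'$.

Let $Q_k$ be the disk of generation $k$ that contains $z$, and let $w_k$ be the total weight of the first $k$ generations. Then $r_{Q_k}^s=e^{-w_k}$. The generations that are not tuned contribute $o(w_k)$ to $w_k$, and $\ln C/\ln N_i\to0$. Hence, almost surely,
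\[
\omega_T(Q_k)\le e^{-(1-o(1))w_k}=r_{Q_k}^{\,s-o(1)}.
\]
Our choice of $m_i'$ also gives $w_{k+1}/w_k\to1$, and $K\cap B(z,r_{Q_k}/2)\subset Q_k$. Therefore $\omega_T(B(z,r))\le r^{s-o(1)}$ as $r\to0$, for $\omega_T$-almost every $z$. So $\omega_T$ gives no mass to sets of dimension less than $s$.
\end{proof}

\end{document}
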